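# The singular locus in infinite-level local Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Infinite-level local Shimura varieties are the fibers of the Beauville–Laszlo morphism from a flag variety to $\mathrm{Bun}_G$. We determine exactly where this morphism is cohomologically smooth. The result holds for every reductive group, over all Newton strata, and after division by any compact subgroup of $G(\mathbf Q_p)$. The singular locus is a union of Springer fibers of rational elements of the Lie algebra. We also show that an individual local Shimura variety, basic or not, is singular wherever the Hodge–Tate period is fixed by a non-nilpotent rational element of the derived Lie algebra. In particular, all CM points of an infinite-level Siegel modular variety are singular.

## 1. Main theorems

Fix primes $p\ne\ell$ and a complete algebraically closed field $C/\mathbf Q_p$. For morphisms of diamonds and v-stacks, *smooth* will mean $\ell$-cohomologically smooth [Sch]. A point with no smooth open neighborhood is *singular*.

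Let $G/\mathbf Q_p$ be a connected reductive group, let $\mu$ be a minuscule cocharacter, and let $\mathcal F\ell$ be the corresponding flag variety over $C$. Modifying the trivial $G$-bundle on the Fargues–Fontaine curve gives the Beauville–Laszlo morphism
$$\beta\colon \mathcal F\ell\to \mathrm{Bun}:=\mathrm{Bun}_G\times\operatorname{Spd}C .$$
Its nonempty fibers $\mathcal M_b$ are the infinite-level local Shimura varieties, and the projection $\pi_{HT}\colon\mathcal M_b\to\mathcal F\ell$ is the Hodge–Tate period map. Write $\mathcal M_b^\tau$ for a fiber of the determinant morphism on $\mathcal M_b$.

Ivanov and Weinstein [IW] proved, for basic data of EL type, that $\mathcal M_b^\tau$ is smooth away from the $p$-divisible groups with extra endomorphisms. Howe [Ho] removed the hypothesis that $b$ be basic and conjectured the corresponding statement for all $G$. Both papers use the Jacobian criterion of [FS], which says nothing about the remaining points. Those points are the subject of this article. To our knowledge, the only case treated in the literature is the modular curve, where [IW] deduce that they are singular from the semistable models of [We].

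Let $\mathfrak g=\operatorname{Lie}G$, a $\mathbf Q_p$-vector space, and fix a nondegenerate invariant symmetric form $\langle\ ,\ \rangle$ on it. For a geometric point $x$ of $\mathcal F\ell$, let $\mathfrak p_x$ be the corresponding parabolic subalgebra. Let $H\subset G(\mathbf Q_p)$ be any compact subgroup, with Lie algebra $\mathfrak h$ and orthogonal $\mathfrak h^\perp\subset\mathfrak g$. We call $x$ *$H$-special* if
$$\mathfrak h^\perp\cap\mathfrak p_x\neq0 .$$
This is a closed condition, since the projective space of $\mathfrak h^\perp$ is compact.

**Theorem 1.1.** *Let $U\subset\mathcal F\ell$ be an $H$-stable open subset. Then $[U/H]\to\mathrm{Bun}$ is smooth if and only if $U$ contains no $H$-special point.*

For example, take $G=\mathrm{GL}_2$ and $\mathcal F\ell=\mathbf P^1$, and let $Z$, $B$, $N$ be the center, a Borel subgroup and its unipotent radical. If $H$ is open in $Z(\mathbf Q_p)$, the singular points are those of degree at most $2$ over $\mathbf Q_p$. For $ZN$ they are the rational points. For $B$ there is just one.

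In general, if $H$ is a small open subgroup of the center, then $\mathfrak h^\perp=\mathfrak g^{\mathrm{der}}$ and $\mathcal M_b/H$ is a disjoint union of spaces $\mathcal M_b^\tau$. So the "if" half of Theorem 1.1 contains the minuscule case of Howe's conjecture. Our main concern is the "only if" half.

Over a basic $b$, which is an open point of $\mathrm{Bun}_G$, smoothness of $\beta$ is equivalent to smoothness of the fiber. Over a non-basic $b$, a singularity of the morphism need not a priori be a singularity of the fiber. Our second theorem concerns the fibers themselves.

**Theorem 1.2.** *Let $b$ be arbitrary. Let $z$ be a geometric point of $\mathcal M_b^\tau$, and put $x=\pi_{HT}(z)$. If $\mathfrak g^{\mathrm{der}}\cap\mathfrak p_x$ contains a non-nilpotent element, then $z$ is a singular point of $\mathcal M^\tau_b$.*

Let $\mathcal S$ be the Siegel modular variety over $C$ with infinite level at $p$, neat level away from $p$, and fixed Weil pairing.

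**Corollary 1.3.** *Let $z\in\mathcal S(C)$ correspond to an abelian variety $A$ with good reduction. If a non-nilpotent element of $\mathfrak{sp}(V_pA)$ preserves the Hodge–Tate filtration, then $z$ is singular. In particular, every CM point of $\mathcal S$ is singular.*

Theorem 1.1 is a complete answer for the morphism. For the individual spaces $\mathcal M_b^\tau$, one case is left open: $b$ is not basic, and $\mathfrak g^{\mathrm{der}}\cap\mathfrak p_x$ is nonzero but consists of nilpotent elements.

The proofs use no integral models. Smoothness forces the cohomology of a quasi-compact open subset to come from a finite level, so we construct classes of arbitrarily deep level. To a nonzero $\lambda\in\mathfrak h^\perp\cap\mathfrak p_x$ we attach characters $\chi_j$ of open subgroups $L_j\subset G(\mathbf Q_p)$, of depth tending to infinity. On a thin tube in a family of fibers of $\beta$, the local system of $\chi_j$ is exactly the kernel of a Fourier transform (Proposition 5.2). This kernel has a distinguished cohomology class. For Theorem 1.1 we detect the class on the core of the tube. For Theorem 1.2 we detect it on the graph of an automorphism.

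Several ingredients come from earlier work. The exponential sheaf is Ramero's [Ra]; see also [AL]. The pairs $(L_j,\chi_j)$ imitate those used to construct supercuspidal representations [Yu], although our $\lambda$ may be nilpotent. Similar subgroups govern the affinoids around CM points in [BW] and [Ta]. Lepage [Le] uses critical points of $\mu_{p^n}$-torsors on curves to produce cohomology at deep level. The use of automorphisms in §5.4 is in the spirit of Strauch's trace formula [St].

## 2. Review of local Shimura varieties at infinite level

### 2.1. Modifications

For a perfectoid space $S$ over $C$, let $X_S$ be the adic Fargues–Fontaine curve. Its divisor $\infty$ has local equation $\xi=p-[p^\flat]$. Let $\mathrm{Gr}$ be the $B_{\mathrm{dR}}^+$-Grassmannian of $G$, with base point $o$.

A point $y\in\mathrm{Gr}(S)$ defines a modification $\mathcal E_y$ of the trivial bundle. An isomorphism $\mathcal E_{y'}\to\mathcal E_y$ is a $G$-valued function $g$ on $X_S\setminus\infty$, meromorphic along $\infty$, with $gy'=y$. In particular a *trivialization* of $\mathcal E_y$ is such a function with $go=y$. Since $\mu$ is minuscule, $\mathcal F\ell$ is the $G(B_{\mathrm{dR}}^+)$-orbit of $\mu(\xi)o$ [SW, Proposition 19.4.2], and $\beta(x)=\mathcal E_x$. Put $d=\dim\mathcal F\ell$.

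Let $\mathcal E$ be a $G$-bundle on $X_S$. Its modifications of type $\mu^{-1}$ form a flag variety $F_{\mathcal E}\to S$ of relative dimension $d$. By [FS, Theorem III.2.4], the locus where the modified bundle is geometrically trivial is open, and the trivializations form a $G(\mathbf Q_p)$-torsor over it. This torsor is $\mathcal M_{\mathcal E}=S\times_{\mathrm{Bun}}\mathcal F\ell$.

For $\mathcal E=\mathcal E_x$ we write $\mathcal M_x$ and $F_x$. Then
$$\mathcal M_x=\{g: g^{-1}x\in\mathcal F\ell\},\qquad \pi_{HT}(g)=g^{-1}x .$$
The map to $F_x$ is $g\mapsto go$, and $G(\mathbf Q_p)$ acts by right multiplication. The fiber of the determinant through $g=1$ is the locus where $g$ takes values in $G^{\mathrm{der}}$.

### 2.2. Charts

Suppose $x=\mu_x(\xi)o$, where $\mu_x$ is a conjugate of $\mu$ over $B_{\mathrm{dR}}^+$. Let $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ be the grading defined by $\mu_x$. The summands $\mathfrak g_{\pm1}$ are abelian and dual to each other. The orthogonal of $\mathfrak g_{-1}$ is $\mathfrak g_{-1}\oplus\mathfrak g_0$, which reduces to $\mathfrak p_x$ modulo $\xi$.

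Choose a basis $f_1,\dots,f_d$ of $\mathfrak g_{-1}$. The big cell of $F_x$ centered at $o$ is the open immersion
$$\mathbf A^d_S\to F_x,\qquad v\mapsto\exp(\tilde v/\xi)\,o,\qquad \tilde v=\sum\tilde v_if_i, \tag{2.1}$$
where $\tilde v_i$ is any lift of $v_i$. The element $\exp(\tilde v/\xi)=\mu_x(\xi)\exp(\tilde v)\mu_x(\xi)^{-1}$ fixes $x$.

We write $B^d(r)$ for the quasi-compact polydisc $|v|\le r$, where $|v|=\max|v_i|$. All radii will be powers of $|p|$.

## 3. The Fargues–Fontaine curve

### 3.1. A covering by two open subsets

For $N\ge2$ put
$$D^+=\{|\xi|\le|p|^N\},\qquad D^-=X_C\setminus\{|\xi|<|p|^N\},\qquad D^0=D^+\cap D^- .$$
On $D^+$ we have $|[p^\flat]|=|p|$. As $N$ grows, the colimit of the rings $\mathcal O(D^+)$ is the local ring $R$ of $X_C$ at $\infty$. It is henselian with residue field $C$, so it contains $\overline{\mathbf Q}_p$. Whenever we choose finitely many data over $R$, we take $N$ large enough that they are defined on $D^+$.

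Let $T$ be a strictly totally disconnected space over $C$. For $?\in\{+,-,0\}$, let $A^?$ be the ring of functions bounded by $1$ on the preimage $D^?_T\subset X_T$. It is the unit ball of the Banach algebra $\mathcal O(D_T^?)$. Every function on $T$ lifts to $\mathcal O(D^+_T)$.

We have $H^1(X_T,\mathcal O)=0$ by [FS, Proposition II.2.5]. Therefore $\mathcal O(D_T^-)\oplus\mathcal O(D_T^+)\to\mathcal O(D^0_T)$ is surjective. By the open mapping theorem there is an integer $\nu=\nu(T)\geq0$ with
$$p^\nu A^0\subset A^-+A^+ . \tag{3.1}$$

### 3.2. The exponential sheaf

Let $\Lambda=\overline{\mathbf F}_\ell$, and fix a character $\psi\colon\mathbf Q_p\to\Lambda^\times$ with kernel $\mathbf Z_p$. Taking the coefficient of $\xi^{-1}$ gives the exact sequence
$$0\to\mathbf Q_p\to H^0(\mathcal O(\infty))\to\mathbf A^1\to0 .$$
Let $\mathcal L_\psi$ be the rank one local system of $\psi$-equivariant functions on this torsor, and let $\mathcal L_\psi(z)$ be its pullback along a function $z$. Then $\mathcal L_\psi(z+z')=\mathcal L_\psi(z)\otimes\mathcal L_\psi(z')$.

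**Lemma 3.1.** *There is a radius $s$ with the following property. Let $z_1,\dots,z_e$ be functions on a spatial diamond $S$ over $C$, and let $q\colon S\times B^e(1)\to S$ be the projection. Then $Rq_!\mathcal L_\psi(\sum z_it_i)$ vanishes where $\max|z_i|\ge s$.*

*Proof.* The space $H^0(\mathcal O(\infty))$ is a perfectoid open disc, hence connected. So $\mathcal L_\psi$ is nonconstant on some $B^1(s)$. The complex $E=R\Gamma_c(B^1(s),\mathcal L_\psi)$ then lies in degree $1$. Additivity and the Künneth formula give $E\otimes E\cong E[-2]$, so $E=0$.

By the Künneth formula we may assume $e=1$ and $|z|\ge s$. The disc $zB^1(1)$ is then stable under translation by $B^1(s)$. Additivity gives $Rq_!\mathcal L_\psi(zt)[-2]\cong Rq_!\mathcal L_\psi(zt)\otimes E=0$. ∎

### 3.3. Small trivializations

Fix an embedding $G\subset\mathrm{GL}_n$. Call a lattice $\mathfrak k\subset\mathfrak g$ *good* if $\mathfrak k\subset p^2M_n(\mathbf Z_p)$ and $[\mathfrak k,\mathfrak k]\subset p^2\mathfrak k$. We use the following standard consequences of the Campbell–Hausdorff formula [DDMS, Chapters 6 and 9]. Let $A$ be a $p$-complete torsion-free $\mathbf Z_p$-algebra.

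- The set $\exp(\mathfrak k\otimes A)$ is a group.
- Its subgroups $\exp(p^i\mathfrak k\otimes A)$ are normal, and $\exp$ carries cosets of $p^i\mathfrak k\otimes A$ onto their cosets.
- For $Y,Y'\in\mathfrak k\otimes A$,
$$\log(e^Ye^{Y'})-Y-Y'\in p^{-1}[\mathfrak k,\mathfrak k]\otimes A. \tag{3.2}$$

A trivialization of $\mathcal E_y$ is *$\mathfrak k$-small* if its restriction to $D^-$ lies in $\exp(\mathfrak k\otimes\mathcal O^+)$. If such trivializations exist v-locally, they form a torsor under $K=\exp\mathfrak k$. The next lemma is a version of Cartan's matrix factorization lemma. What matters for us is that $\nu$ does not depend on $\mathfrak k$.

**Lemma 3.2.** *Let $S$ be a spatial diamond over $C$, let $T\to S$ be a strictly totally disconnected cover, and let $\nu=\nu(T)$. Suppose that $y\in\mathrm{Gr}(S)$ is given over $T$ by $e^Yo$, where $Y\in\mathfrak g\otimes\mathcal O(D_T^+)[1/\xi]$ is nilpotent. Suppose $Y\in p^\nu\mathfrak k\otimes A^0$ for a good lattice $\mathfrak k$.*

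1. *The $\mathfrak k$-small trivializations of $\mathcal E_y$ form a $K$-torsor over $S$.*
2. *If $e^Y$ fixes $x\in\mathcal F\ell(S)$, then every $\mathfrak k$-small trivialization $g$ satisfies $g^{-1}x\in\exp(\mathfrak k\otimes\mathcal O^+)x$.*
3. *Let $\eta\colon\mathfrak g\to\mathbf Q_p$ be linear, with $\eta([\mathfrak k,\mathfrak k])\subset p^{\nu+1}\mathbf Z_p$. Suppose $\eta(Y)\equiv\tilde z/\xi \pmod{p^\nu A^0}$, where $\tilde z\in\mathcal O(D^+_T)$ lifts a function $z$ on $S$. Then $\chi=\psi\circ\eta\circ\log$ is a character of $K$, and the sheaf of $\chi$-equivariant functions on the torsor in (1) is $\mathcal L_\psi(z)$.*

*Proof.* Let $Z\in p^i\mathfrak k\otimes A^0$ with $i\ge\nu$. By (3.1) we can write $Z=Z_-+Z_+$ with $Z_\pm\in p^{i-\nu}\mathfrak k\otimes A^\pm$. Since $[Z_-,Z_+]=[Z_-,Z]$, all higher Campbell–Hausdorff terms of $e^{Z_-}e^{Z_+}$ lie in $p^{i+1}\mathfrak k\otimes A^0$. Hence
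$$e^{-Z_-}e^Ze^{-Z_+}\in\exp(p^{i+1}\mathfrak k\otimes A^0).$$
Iterating, we obtain $e^Y=\gamma_-\gamma_+$ with $\gamma_\pm\in\exp(\mathfrak k\otimes A^\pm)$. The functions $\gamma_-$ on $D^-_T$ and $e^Y\gamma_+^{-1}$ on $D^+_T\setminus\infty$ glue to a $\mathfrak k$-small trivialization $g$. This proves (1). It also proves (2), since $g^{-1}x=\gamma_+x$.

In (3), $\chi$ is a character by (3.2). The same formula gives
$$\tilde z/\xi-\eta(\log\gamma_-)-\eta(\log\gamma_+)\in p^\nu A^0\subset A^-+A^+ .$$
Thus $\tilde z/\xi=\phi_-+\phi_+$, with $\phi_\pm\in\mathcal O(D_T^\pm)$ and $\phi_-\equiv\eta(\log\gamma_-)\pmod{A^-}$. The function $\phi_-$ extends to a section of $\mathcal O(\infty)$ lying over $z$.

To a small trivialization $g$, assign the set of sections of $\mathcal O(\infty)$ over $z$ which are congruent to $\eta(\log g)$ modulo $\mathcal O^+$ on $D^-$. We have shown that this set is locally nonempty, so it is a coset of $\mathbf Z_p$. The assignment is a map of torsors over $S$, equivariant for $\eta\circ\log\colon K\to\mathbf Q_p/\mathbf Z_p$. This proves (3). ∎

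## 4. Cohomological smoothness

Let $f$ be a separated morphism of small v-stacks which is representable in locally spatial diamonds, compactifiable, and locally of finite transcendence dimension. These conditions hold for the morphisms in Theorem 1.1. By [Sch, Definition 23.8], $f$ is smooth if, after every base change to a strictly totally disconnected space, the functor $Rf^!$ on $\mathbf F_\ell$-complexes is $f^*$ tensored with an invertible object.

We use the following facts from [Sch, §§23–24]. Smoothness is stable under base change and is étale local on the source. If $f$ is a separated étale map followed by $\mathbf A^d_S\to S$, then $Rf^!=f^*(d)[2d]$. If $f$ is smooth and quasi-compact, then $Rf_!$ preserves bounded constructible $\mathbf F_\ell$-complexes [Sch, Proposition 23.12].

Fix a good lattice $\mathfrak k_0$, and put $K_m=\exp(p^m\mathfrak k_0)$. Theorem 1.1 is unchanged when $H$ is replaced by an open subgroup. So, taking $\mathfrak k_0$ small, we may and do assume
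$$H=\exp(\mathfrak h\cap\mathfrak k_0). \tag{4.1}$$
For a $K_0$-torsor $\tilde V\to V$, let $\mathcal F$ be the direct image of $\Lambda$ along $\tilde V/H\to V$. It is the sheaf attached to the representation $C^\infty(K_0/H)$. Since $K_0$ is pro-$p$, there is a decomposition by level,
$$\mathcal F=\bigoplus_{m\ge0}\mathcal F^m ,$$
in which $\bigoplus_{i\le m}\mathcal F^i$ corresponds to the $K_m$-invariants. It is defined over $\mathbf F_\ell$. Put $\mathcal F^{>m}=\bigoplus_{i>m}\mathcal F^i$. For a locally closed subset $\Omega$, write $\Lambda_\Omega$ for the constant sheaf on $\Omega$ extended by zero.

**Lemma 4.1.** *Let $S$ be a spatial diamond, let $f\colon V=S\times B^d(r)\to S$ be the projection, and let $\Omega\subset V$ be a difference of two quasi-compact open subsets. If $\tilde V/H\to S$ is smooth, then $Rf_!(\mathcal F^{>m}\otimes\Lambda_\Omega)=0$ for large $m$.*

*Proof.* With $\mathbf F_\ell$-coefficients, the complex $\bigoplus_mRf_!(\mathcal F^m\otimes\Lambda_\Omega)$ is bounded and constructible on the quasi-compact space $S$. So almost all summands vanish. ∎

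## 5. Proofs of the main theorems

### 5.1. The non-special locus

We first prove the "if" half of Theorem 1.1. Assume that $U$ has no $H$-special point. Let $S$ be strictly totally disconnected, let $\mathcal E$ be a $G$-bundle on $X_S$, and put $\mathcal M_U=\pi_{HT}^{-1}(U)\subset\mathcal M_{\mathcal E}$.

We have $\mathcal M_{\mathcal E}/H=\varprojlim_m\mathcal M_{\mathcal E}/HK_m$. Each $HK_m$ is the exponential of the good lattice $(\mathfrak h\cap\mathfrak k_0)+p^m\mathfrak k_0$, which again satisfies (4.1). Hence, allowing $K_0$ to be replaced by one of these groups, the étale site of $\mathcal M_U/H$ has a basis of objects $\tilde V/H$ of the following form:

- $V$ is quasi-compact, separated and étale over a big cell $\mathbf A^d_S\subset F_{\mathcal E}$;
- $\tilde V\to V$ is a reduction of the $G(\mathbf Q_p)$-torsor to $K_0$, with $\pi_{HT}(\tilde V)\subset U$.

Let $f\colon V\to S$ be the structure map.

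**Proposition 5.1.** *We have $Rf_!\mathcal F^m=0$ for all large $m$.*

*Proof.* Since $V$ is quasi-compact and étale over $\mathbf A^d_S$, sufficiently small translations lift to $V$, and two lifts agree on a smaller polydisc. This follows from [Sch, Proposition 11.23], as $V$ is the limit of the spaces $V\times B^d(|p|^j)$. For large $j$ we obtain open neighborhoods
$$W_j=\{(y,y+t):|t|\le|p|^j\}\subset V\times_SV$$
of the diagonal. Both projections $p_1,p_2\colon W_j\to V$ are trivial polydisc bundles. Put
$$\mathcal K_j=Rp_{1!}(p_2^*\mathcal F^m|_{W_j}).$$
These complexes lie in degrees $[0,2d]$. Computing by means of $p_2$, we see that $Rf_!\mathcal K_j=Rf_!\mathcal F^m(-d)[-2d]$, and that the maps $\mathcal K_{j+1}\to\mathcal K_j$ become isomorphisms under $Rf_!$. It therefore suffices to show that some composite of these maps is zero.

Choose a strictly totally disconnected cover $S'\to\tilde V$. Over $S'$ we have $\mathcal E=\mathcal E_x$, with $x\in U(S')$. By lifting coordinates on big cells of $\mathcal F\ell$, we obtain a cocharacter $\mu_x$ and a basis $f_i$ as in §2.2, defined on $D^+_{S'}$. For large $j$ the chart (2.1) lifts to an open immersion
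$$B_j:=S'\times B^d(|p|^j)\to S'\times_SV .$$
The change of coordinates between this chart and $t$ fixes the origin. It and its inverse are bounded on a fixed polydisc. So there is an integer $i_0$ such that $W_{j+i_0}\subset B_j\subset W_{j-i_0}$ over $S'$ for all large $j$.

Each $B_j$ is a rescaling of $S'\times B^d(1)$. We may therefore apply Lemma 3.2 using one cover $T$ and one choice of lifts of the coordinates. There is an integer $i_1$, independent of $j$, such that the torsor over $B_j$ reduces to $K_{j-i_1}$ for large $j$. This reduction is contained in $p_2^*\tilde V$, because that holds along $v=0$ and the fibers of $B_j\to S'$ are connected.

Let $m$ be large and $2m/3\le j\le 3m/4$. By (4.1), the level $m$ part of $C^\infty(K_0/H)$ restricts to $K_{j-i_1}$ as a sum of characters
$$\exp(Z)\mapsto\psi(p^{-m}\langle\lambda,Z\rangle),\qquad \lambda\in\mathrm{Ad}(K_0)\mathfrak h^\perp,\quad\langle\lambda,\mathfrak k_0\rangle=\mathbf Z_p .$$
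By Lemma 3.2(3), the corresponding summands of $p_2^*\mathcal F^m|_{B_j}$ are the sheaves $\mathcal L_\psi(p^{-m}\sum z_iv_i)$, where $z_i=\langle\lambda,f_i\rangle\bmod\xi$.

These $\lambda$ range over a compact set. None of them lies in $\mathfrak p_x$ at any point of $S'$, because $\pi_{HT}(\tilde V)$ is $K_0$-stable and contained in $U$. Hence $\max|z_i|$ has a positive lower bound on $S'$, uniform in $\lambda$. By Lemma 3.1, the compactly supported direct image of $p_2^*\mathcal F^m$ along $B_j\to S'$ vanishes.

It follows that $\mathcal K_{j+i_0}\to\mathcal K_{j-i_0}$ is zero on cohomology sheaves. For large $m$ the range of $j$ is long enough to compose $2d+1$ such maps, and their composite is zero. ∎

Let $\tilde f\colon\tilde V/H\to S$ be the structure map. Haar measure and the trace of $f$ give a natural map $\tilde f^*M(d)[2d]\to R\tilde f^!M$. On global sections it is the map
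$$\bigoplus_mR\mathrm{Hom}(Rf_!\mathcal F^m,M)\to\prod_mR\mathrm{Hom}(Rf_!\mathcal F^m,M),$$
with $\mathcal F^m$ taken over $\mathbf F_\ell$. This is an isomorphism by Proposition 5.1. The same argument applies to every object of our basis lying over $\tilde V/H$. So $R\tilde f^!=\tilde f^*(d)[2d]$, and $[U/H]\to\mathrm{Bun}$ is smooth.

### 5.2. A family of modifications through a special point

Let $\lambda\in\mathfrak h^\perp$ be nonzero. Let $\mathcal F\ell^\lambda$ be the reduced $\overline{\mathbf Q}_p$-variety defined by the condition $\lambda\in\mathfrak p_x$. Consider the Zariski dense open subset on which this variety is nonsingular and the rank of $\operatorname{ad}\lambda$ on the nilradical of $\mathfrak p_x$ is locally constant. Let $x$ be a $C$-point of this subset, and let $c$ be the rank at $x$.

Since $R$ is henselian, $x$ lifts to an $R$-point of the same subset. We obtain a cocharacter $\mu_x$ over $R$ such that $\lambda\in\mathfrak g_{-1}\oplus\mathfrak g_0$ and the endomorphism $\operatorname{ad}\lambda$ of $\mathfrak g_{-1}$ has free cokernel. We may therefore choose the basis $f_1,\dots,f_d$ of $\mathfrak g_{-1}$, and elements $e_1,\dots,e_c\in\mathfrak g_1$, so that
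$$[\lambda,f_i]=0\quad(i>c),\qquad\langle\lambda,[e_i,f_{i'}]\rangle=\delta_{ii'}\quad(i\le c,\ i'\le d). \tag{5.1}$$
We also allow further elements $e_{c+1},\dots,e_{c'}\in\mathfrak g_1$ commuting with $\lambda$. In §5.3 we will have $c'=c$, and in §5.4 we will have $c'=d$.

Let $P$ be the perfectoid closed unit polydisc with coordinates $n_1,\dots,n_{c'}$ and their $p$-power roots. Put
$$\tilde n=\sum[n_i^\flat]e_i,\qquad x_n=\exp(\tilde n)x\in\mathcal F\ell(P).$$
The chart (2.1) for $x_n$ is
$$v\mapsto e^{Y(n,v)}o,\qquad Y(n,v)=\xi^{-1}\mathrm{Ad}(\exp\tilde n)\,\tilde v .$$
Write $v=(w,u)$, where $w$ consists of the first $c$ coordinates.

We now introduce a large integer $k$, a radius $r\le|p|^{6k}$, and an integer $j$ which is large compared with $k$ and $r$. The symbol $O(p^a)$ denotes a quantity of norm at most a constant times $|p|^a$, where the constant is independent of $k$, $r$ and $j$. Define
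$$V=P\times B^d(r),\qquad P_j=\{|n_1|,\dots,|n_c|\le|p|^{j-3k}\}\subset P,$$
$$V_j=P_j\times\{|w|\le|p|^{j+k},\ |u|\le r\}\subset V .$$
Let $\mathfrak g_\lambda$ be the centralizer of $\lambda$ in $\mathfrak g$. Define a good lattice, a group, and a function on that group by
$$\mathfrak l_j=(\mathfrak k_0\cap\mathfrak g_\lambda)+p^j\mathfrak k_0,\qquad L_j=\exp\mathfrak l_j,\qquad\chi_j(\exp Z)=\psi(p^{k-2j}\langle\lambda,Z\rangle).$$

**Proposition 5.2.** *Let $k$ be sufficiently large. Then the $\mathfrak k_0$-small trivializations form a $K_0$-torsor $\tilde V\to V$, and the $\mathfrak l_j$-small trivializations form an $L_j$-torsor $\tilde V_j\to V_j$. The function $\chi_j$ is a character, and the sheaf of $\chi_j$-equivariant functions on $\tilde V_j$ is*
$$\mathcal L_j\cong\mathcal L_\psi\Big(p^{k-2j}\sum_{i\le c}n_iw_i\Big). \tag{5.2}$$

*Proof.* Rescaling $n_i^\flat$ by powers of $p^\flat$ and $v_i$ by powers of $p$ identifies $V$ and each $V_j$ with $P\times B^d(1)$. So we may use one cover $T$, one constant $\nu$, and one choice of lifts of the rescaled coordinates $v_i$. Recall that $|[p^\flat]|=|p|$ on $D^+$.

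On $V$ we have $Y=O(p^{6k})$. The first claim follows from Lemma 3.2(1).

Write $\tilde n=\tilde n'+\tilde n''$, where $\tilde n'$ collects the terms with $i\le c$. Likewise write $\tilde v=\tilde w+\tilde u$. On $V_j$ we have
$$\tilde n'=O(p^{j-3k}),\qquad\tilde w=O(p^{j+k}),\qquad\tilde u=O(p^{6k}),$$
and therefore
$$Y=\xi^{-1}\mathrm{Ad}(\exp\tilde n'')\tilde u+O(p^{j+k}).$$
The first term commutes with $\lambda$ and is $O(p^{6k})$. So $Y\in p^\nu\mathfrak l_j\otimes A^0$ for large $k$.

Next, $\exp\tilde n''$ fixes $\lambda$, and $\langle\lambda,\tilde v\rangle=0$. Together with (5.1), this gives
$$\xi\langle\lambda,Y\rangle=\langle\lambda,[\tilde n',\tilde v]\rangle+\tfrac12\langle\lambda,[\tilde n',[\tilde n',\tilde v]]\rangle=\sum_{i\le c}[n_i^\flat]\tilde w_i+O(p^{2j}).$$
Finally, $\langle\lambda,[\mathfrak g_\lambda,\mathfrak g]\rangle=0$, so $\langle\lambda,[\mathfrak l_j,\mathfrak l_j]\rangle=O(p^{2j})$. After multiplication by $p^{k-2j}$, both error terms are $O(p^k)$. Lemma 3.2(3) now applies with $\eta=p^{k-2j}\langle\lambda,\cdot\rangle$. ∎

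Since $\lambda\in\mathfrak h^\perp$, the character $\chi_j$ is trivial on $H\cap L_j$. A section of $\mathcal L_j$ therefore extends to an $H$-invariant function on $\tilde V$ supported on $\tilde V_jH$. This makes $\mathcal L_j$ a subsheaf of $\mathcal F|_{V_j}$, and it is a direct summand because $L_j$ is pro-$p$. For fixed $m$ and large $j$, the character $\chi_j$ is nontrivial on $K_j\subset K_m\cap L_j$. We conclude:
$$\mathcal L_j\text{ is a direct summand of }\mathcal F^{>m}|_{V_j}\text{ for all large }j. \tag{5.3}$$

### 5.3. Proof of Theorem 1.1

It remains to prove the "only if" half. Suppose that $[U/H]\to\mathrm{Bun}$ is smooth, and that $U$ meets $\mathcal F\ell^\lambda$ for some nonzero $\lambda\in\mathfrak h^\perp$. A Zariski dense open subset is analytically dense, so $U$ contains a point $x$ as in §5.2. Take $c'=c$.

Choose $\mathfrak k_0$ so small that $\exp(\mathfrak k_0\otimes\mathcal O^+)x\subset U$. Fix a large $k$, and put $r=|p|^{6k}$. For large $j_0$ we have $x_n\in\exp(\mathfrak k_0\otimes\mathcal O^+)x$ on $P_{j_0}$. By Lemma 3.2(2), the restriction of $\tilde V/H$ to $P_{j_0}$ is open in $P_{j_0}\times_{\mathrm{Bun}}[U/H]$. It is therefore smooth over $P_{j_0}$. By Lemma 4.1 there is an $m$ with
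$$R\Gamma_c(P_j\times B^d(r),\mathcal F^{>m})=0\qquad\text{for all }j\ge j_0. \tag{5.4}$$

Take $j$ as in (5.3). The subspace $Q_j=\{w=0\}$ is closed in $P_j\times B^d(r)$ and is contained in $V_j$. By (5.3), the restriction map
$$H_c^{2d}(V_j,\mathcal L_j)\to H^{2d}_c(Q_j,\mathcal L_j)=H_c^{2d}(Q_j,\Lambda) \tag{5.5}$$
factors through the cohomology of (5.4). So it is zero.

We obtain a contradiction by showing that (5.5) is nonzero. Tate twists play no role and are omitted. By the Künneth formula we may discard the variables $u$, which changes the degree to $2c$. After rescaling, $P_j$ is the perfectoid cover of $B^c(1)$, and $\mathcal L_j$ is the pullback of the sheaf
$$\mathcal L=\mathcal L_\psi\Big(p^{-k}\sum n_iw_i\Big)\quad\text{on }B^c(1)\times B^c(1).$$

Let $q$ be the projection $(n,w)\mapsto w$. The sheaf $\mathcal L$ is trivial along $\{n=0\}$, so the cycle class of this section defines an element of $H^{2c}(B^c(1),Rq_!\mathcal L)$. By Lemma 3.1, for large $k$ the complex $Rq_!\mathcal L$ is supported on the subset $\{|w|<|p|\}$, which is proper over $C$. Our element therefore lies in
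$$H_c^{2c}(B^c(1),Rq_!\mathcal L)=H^{2c}_c(B^c(1)\times B^c(1),\mathcal L).$$
Its restriction to $\{w=0\}$ is the class of the origin, which generates $H_c^{2c}(B^c(1),\Lambda)$.

This class remains nonzero on the perfectoid cover. Indeed, $\Lambda$ is the direct summand of $\mathbf Z_p(1)^c$-invariants in the direct image of $\Lambda$ along that cover. So (5.5) is nonzero. ∎

### 5.4. Proof of Theorem 1.2

In §5.3 the isomorphism class of $\mathcal E_{x_n}$ was free to vary with $n$. It must now stay fixed. We will pull the family of §5.2 back along the Hodge–Tate period map, and replace $Q_j$ by the graph of an automorphism.

**Step 1: Setup.** Enlarge $C$ so that $z$ is a $C$-point. Use $z$ to identify $\mathcal M_b$ with $\mathcal M_x$, so that $z$ becomes $g=1$. Taking a Jordan component, we find a nonzero semisimple $\lambda\in\mathfrak g^{\mathrm{der}}\cap\mathfrak p_x$. Let $M$ be its centralizer in $G$, and let $\mathfrak r=[\lambda,\mathfrak g]$.

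The variety $\mathcal F\ell^\lambda$ is a disjoint union of flag varieties of $M$. So §5.2 applies to $x$, and we may take $\mu_x$ with values in $M$. Choose $f_1,\dots,f_c$ and $e_1,\dots,e_c$ in $\mathfrak r\otimes R$. Let $e_{c+1},\dots,e_d$ be a basis of the centralizer of $\lambda$ in $\mathfrak g_1$. The $n_i$ are then coordinates on a big cell of $\mathcal F\ell$ centered at $x$, and $Mx$ meets this cell in $\{n_1=\dots=n_c=0\}$.

All the elements $Y(n,v)$ lie in the derived Lie algebra. We may therefore use §§3, 4 and 5.2 with lattices in $\mathfrak g^{\mathrm{der}}$, and with $H=1$. Choose $\mathfrak k_0\subset\mathfrak g^{\mathrm{der}}$ of the form $\mathfrak m_0\oplus\mathfrak r_0$, with $\mathfrak m_0\subset\mathfrak g_\lambda$ and $\mathfrak r_0\subset\mathfrak r$.

For small $r_1$, the $\mathfrak k_0$-small trivializations form a $K_0$-torsor $\tilde B$ over the polydisc $B=B^d(r_1)\subset F_x$. As $\mathfrak k_0$ and $r_1$ shrink, the spaces $\tilde B$ form a basis of neighborhoods of $z$ in $\mathcal M_b^\tau$. Assume for contradiction that $\tilde B$ is smooth.

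**Step 2: A moving chart.** Let $N=\{u=0\}\subset B$, let $\tilde N$ be its preimage in $\tilde B$, and put
$$S=\{(g,n)\in\tilde N\times P:\ g^{-1}x=x_n\}.$$
For $s=(g,n)\in S$, write $y=go\in N$. If $\mathfrak k_0$ is small, Lemma 3.2(2) shows that $\pi_{HT}(\tilde N)$ lies in the unit polydisc $|n|\le1$. Thus $S\to\tilde N$ is a pullback of the perfectoid cover of that polydisc.

Left multiplication by $g$ identifies $\mathcal M_{x_n}\to F_{x_n}$ with $\mathcal M_x\to F_x$. This gives charts on $F_x$ centered at $y$:
$$\iota_s(v)=g\,e^{Y(n,v)}o .$$
For $s=(1,0)$, this is the original chart. As $\mathfrak k_0$ and $r_1$ shrink, $S$ shrinks to this one point. By quasi-compactness we may therefore assume $|\iota_s(v)-y-v|\le|p|$ on $S\times B^d(1)$. Since $\iota_s(0)=y$, the Schwarz lemma gives
$$|\iota_s(v)-y-v|\le|p|\,|v| . \tag{5.6}$$
In particular $\iota_s$ maps $B^d(r)$ isomorphically onto $y+B^d(r)$.

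From now on $V$, $\tilde V$, $V_j$ and $\mathcal L_j$ denote the pullbacks along $S\to P$ of the objects of §5.2. We write $S_j$ for the preimage of $P_j$, and $f\colon V\to S$ for the projection.

If $r\le r_1$, then $\iota$ identifies $V$ with an open subspace of $S\times B$. It identifies $\tilde V$ with the preimage of this subspace in $S\times\tilde B$, because the two reductions to $K_0$ agree along $v=0$. Hence $\tilde V\to S$ is smooth. Put
$$\Omega=\{|u|<r\}\subset V .$$
By Lemma 4.1 there is an $m$, depending on $r$, such that
$$Rf_!(\mathcal F^{>m}\otimes\Lambda_\Omega)=0. \tag{5.7}$$

**Step 3: An automorphism.** Let $a\in K_0$ be the exponential of a small nonzero multiple of $\lambda$. It fixes $x$. It acts linearly on the chart $B$, preserves $N$, and fixes no nonzero vector of $N$. The automorphism $g\mapsto aga^{-1}$ of $\tilde B$ lifts this action and preserves small trivializations.

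The order of the remaining choices is as follows. Having fixed $a$, we take $k$ large, then $r$ small, then $m$ as in (5.7), and finally $j$ large.

Let $N_1=\{|ay-y|\le r\}\subset N$, and let $S_1\subset S$ be its preimage. For small $r$ the closure of $N_1$ in $N$ is proper over $C$. The graph of $s\mapsto ay$ is closed in $S\times B$. It meets $V$ in the graph of the map $\sigma(s)=\iota_s^{-1}(ay)$, which is defined on $S_1$. By (5.6),
$$|\sigma(s)-(ay-y)|\le|p|\,|ay-y| . \tag{5.8}$$
The $u$-coordinates of $ay-y$ vanish, so the graph of $\sigma$ lies in $\Omega$.

We can restrict to this graph and then evaluate functions at the point $aga^{-1}$, which lies over $ay$. This defines a morphism
$$\Phi\colon Rf_!(\mathcal F\otimes\Lambda_\Omega)\to\Lambda_{S_1}.$$
The fibers of $S\to N$ are profinite. Averaging along them, first over $\mathbf Z_p(1)^d$ and then over $K_0$, defines a map
$$\textstyle\int\colon H^{2c}(S,\Lambda_{S_1}(c))\to H^{2c}(N,\Lambda_{N_1}(c))=H_c^{2c}(N_1,\Lambda(c))=\Lambda .$$

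**Step 4: A cohomology class.** By (5.2), $\mathcal L_j$ is constant along $\{w=0\}$. Let $\mathbf 1$ be its section over $\{w=0\}$ which, along $v=0$, takes the value $1$ at the point $g$.

The subset $\{w=0,\ |u|<r\}$ of $V_j$ is proper over $S_j$. So the cycle class of $\{w=0\}$, multiplied by $\mathbf 1$, defines a class
$$\alpha\in H^{2c}\big(S_j,\ Rf_!(\mathcal L_j\otimes\Lambda_\Omega)(c)\big).$$
Here $\mathcal L_j$ is extended by zero from $V_j$ to $V$. By (5.2) and Lemma 3.1, the complex of coefficients vanishes where $\max_{i\le c}|n_i|\ge|p|^{j-3k+1}$. Its support thus lies in a closed subset of $S$ contained in $S_j$. Hence $\alpha$ extends uniquely to a class on $S$. By (5.3) and (5.7),
$$\Phi(\alpha)=0. \tag{5.9}$$

We will show, on the other hand, that
$$\int\Phi(\alpha)=\frac{\#\Gamma}{[K_0:L_j]}, \tag{5.10}$$
where $\Gamma$ is the set of fixed points of $a$ on $K_0/L_j$, and that the right side is a power of $p$. This contradicts (5.9).

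**Step 5: The fixed cosets.** Successive approximation gives $K_0=\exp(\mathfrak r_0)\exp(\mathfrak m_0)$. So the map
$$\mathfrak r_0/p^j\mathfrak r_0\to K_0/L_j,\qquad Z\mapsto e^ZL_j,$$
is surjective. It is bijective because both sides have the same cardinality. Since $a\in L_j$, it intertwines $\mathrm{Ad}(a)$ with left multiplication by $a$. Thus $\Gamma$ corresponds to the kernel of $\mathrm{Ad}(a)-1$, and its order is a power of $p$.

The operator $\mathrm{Ad}(a)-1$ is invertible on $\mathfrak r$. Hence every coset in $\Gamma$ has the form $e^ZL_j$ with $Z=O(p^j)$. Since $\langle\lambda,[Z,\lambda]\rangle=0$, we have
$$\langle\lambda,\mathrm{Ad}(e^{-Z})\lambda-\lambda\rangle=O(p^{2j}).$$
For large $k$ this gives $\chi_j(e^{-Z}ae^Z)=\chi_j(a)$. As $\chi_j$ is a character of $L_j$, we obtain
$$\chi_j(g^{-1}aga^{-1})=1\qquad\text{for all }g\in K_0\text{ with }gL_j\in\Gamma. \tag{5.11}$$

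**Step 6: Proof of (5.10).** By (5.8), the graph of $\sigma$ meets $V_j$ exactly over
$$S_2=S_j\cap\{|ay-y|\le|p|^{j+k}\}.$$
The inequality $|ay-y|\le|p|^{j+k}$ implies $y=O(p^{j+k})$. So for large $k$, all the polydiscs $y+B^d(|p|^{j+k})$ in question lie in a polydisc about the origin over which $p^j\mathfrak k_0$-small trivializations exist.

Over this polydisc, the position of a point $g\in\tilde B$ relative to these trivializations is a locally constant function $\bar g\in K_0/K_j$. We have $\overline{aga^{-1}}=a\bar ga^{-1}$.

Let $s=(g,n)\in S_2$. Over the connected space $y+B^d(|p|^{j+k})$, the $L_j$-torsor $\tilde V_j$ contains $g$. It is therefore $\{g':\bar g'\in\bar gL_j\}$. Nonzero sections of $\mathcal L_j\subset\mathcal F$ are supported exactly on this torsor. So evaluation at $aga^{-1}$ is nonzero on $\sigma^*\mathcal L_j$ exactly when $\bar gL_j\in\Gamma$. Put
$$S_3=\{s\in S:\ |ay-y|\le|p|^{j+k},\ \bar gL_j\in\Gamma\}.$$

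On $S_3$, Lemma 3.2(2) and Step 5 show that $g^{-1}x$ is obtained from a point of $\exp(\mathfrak m_0)x$ by applying $\exp(O(p^j))$. Hence $n_1,\dots,n_c$ are $O(p^j)$ there. For large $k$, the closure of $S_3$ therefore lies in $S_j$.

Thus, on the summand $\mathcal L_j$, the morphism $\Phi$ factors through $\Lambda_{S_3}$, and $\Phi(\alpha)$ can be computed over $S_j$. Let $\sigma_w\colon S_3\to\mathbf A^c$ be the $w$-component of $\sigma$. By the definition of $\alpha$, the class $\Phi(\alpha)$ is the image of
$$\mathbf 1(aga^{-1})\cdot\sigma_w^*[0]\in H^{2c}_{\{y=0\}}(S_3,\Lambda(c)),$$
where $[0]$ is the cycle class of the origin.

Along $\{y=0\}$ we have $g\in K_0$ and $\sigma=0$. There $\mathbf 1(aga^{-1})=\chi_j(g^{-1}aga^{-1})=1$, by (5.11).

By (5.8), the linear homotopy from $\sigma_w$ to $s\mapsto ay-y$, parametrized by $B^1(1)$, has zero locus $\{y=0\}$ throughout. The map $a-1$ is an invertible linear map on the span of $N$. So $\sigma_w^*[0]$ is the pullback to $S_3$ of the class of the origin of $N$. Finally, the fiber of $S_3$ over the origin has measure $\#\Gamma/[K_0:L_j]$. This proves (5.10), and with it the theorem. ∎

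### 5.5. Proof of Corollary 1.3

By the Serre–Tate theorem, the residue polydisc of $A$ in the Siegel modular variety is an open subspace of the symplectic Rapoport–Zink space attached to the special fiber of $A[p^\infty]$. This identification respects Tate modules. The Rapoport–Zink tower is the tower of local Shimura varieties for the symplectic similitude group [SW, Corollary 24.3.5], and fixing the Weil pairing amounts to fixing $\tau$. So $z$ has an open neighborhood isomorphic to an open subspace of some $\mathcal M_b^\tau$, and Theorem 1.2 applies.

If $A$ has complex multiplication, it has good reduction over $\mathcal O_C$. The center of $\operatorname{End}(A)\otimes\mathbf Q$ is a product of CM fields, on which the Rosati involution is complex conjugation. A nonzero purely imaginary element acts as a nonzero semisimple element of $\mathfrak{sp}(V_pA)$, and it preserves the Hodge–Tate filtration. ∎

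## References

[AL] J. Anschütz and A.-C. Le Bras, *A Fourier transform for Banach–Colmez spaces*, J. Eur. Math. Soc., DOI 10.4171/JEMS/1480.

[BW] M. Boyarchenko and J. Weinstein, *Maximal varieties and the local Langlands correspondence for $GL(n)$*, J. Amer. Math. Soc. 29 (2016).

[DDMS] J. Dixon, M. du Sautoy, A. Mann and D. Segal, *Analytic pro-$p$ groups*, 2nd ed., Cambridge University Press, 1999.

[FS] L. Fargues and P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[Ho] S. Howe, *A cohomological smoothness conjecture for moduli of mixed characteristic local shtukas with one leg*, arXiv:2508.11595.

[IW] A. Ivanov and J. Weinstein, *The smooth locus in infinite-level Rapoport–Zink spaces*, Compos. Math. 156 (2020).

[Le] E. Lepage, *Resolution of non-singularities for Mumford curves*, arXiv:1111.5342.

[Ra] L. Ramero, *On a class of étale analytic sheaves*, J. Algebraic Geom. 7 (1998).

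[Sch] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[SW] P. Scholze and J. Weinstein, *Berkeley lectures on $p$-adic geometry*, Annals of Mathematics Studies 207, 2020.

[St] M. Strauch, *Deformation spaces of one-dimensional formal modules and their cohomology*, Adv. Math. 217 (2008).

[Ta] Y. Takaya, *Geometry around unramified CM points*, arXiv:2609.24667.

[We] J. Weinstein, *Semistable models for modular curves of arbitrary level*, Invent. Math. 205 (2016).

[Yu] J.-K. Yu, *Construction of tame supercuspidal representations*, J. Amer. Math. Soc. 14 (2001).
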